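# The scaling limit of the resistance metric and the random walk on one-dimensional critical long-range percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider critical long-range percolation on $\mathbb Z$ with any parameter $\beta>0$, and let $\delta=\delta(\beta)$ be its resistance exponent. We prove that the effective resistance at scale $n$, divided by $n^\delta$, converges to a self-similar random resistance metric. We also prove that simple random walk, run for times of order $n^{1+\delta}$, converges to a diffusion on the limiting space. This answers a question of Ding, Fan and Huang.

## 1. Introduction

Fix $\beta>0$. Let $G$ be the random graph on $\mathbb Z$ in which consecutive integers are adjacent and every other pair $i,j$ is adjacent, independently, with probability
$$1-\exp\Big(-\beta\int_i^{i+1}\!\!\int_j^{j+1}|x-y|^{-2}\,dx\,dy\Big).$$
Write $R_G$ for the effective resistance with unit conductances.

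### Previous work

The graph distance of this model is well understood. Its growth exponent exists by Ding and Sly [DS] and Bäumler [B]. Ding, Fan and Huang constructed its scaling limit [DFH1] and studied the geodesics of that limit [DFH2].

The random walk is recurrent [Be]. If the decay exponent $2$ is replaced by one in $(1,2)$, or by one larger than $2$, the walk converges to a stable process or to Brownian motion, respectively [CS]. At the critical exponent, the order of the resistance was found in [DFH4], building on [DFH3]. The following is the only result about the model that we use.

**Theorem A** ([DFH4, Theorem 1.1]; for the form (A1) see [FH, §3.1]). *There is $\delta=\delta(\beta)\in(0,1)$ such that:*

- **(A1)** *In the subgraph induced on $[0,n)$, the expected resistance between any two vertices is at most $Cn^\delta$.*
- **(A2)** *The variables $n^\delta/R_G(0,[-n,n]^c)$, $n\ge1$, are tight.*
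- **(A3)** *The variables $n^\delta/R_G([-n,n],[-2n,2n]^c)$, conditioned on no edge joining these two sets, are tight.*

Fan and Huang [FH] deduced that the spectral dimension is $2/(1+\delta)$. Fan, Huang and Kumagai [FHK] showed that for a fixed typical $G$ the heat kernel oscillates from scale to scale. A scaling limit can therefore only hold in distribution.

The scaling limits of the resistance and of the walk are asked for in [DFH4, §1], where the problem is called a major challenge. One obstacle noted there is that resistance is not a length metric, so the method of [DFH1] does not apply. We obtain both limits.

### Results

Let $\omega$ be a Poisson process of pairs $\{x,y\}\subset\mathbb R$, called *chords*, with intensity $\pi=\beta|x-y|^{-2}dx\,dy$ on $\{x<y\}$. The vertices of $G_n$ are the *cells* $[v/n,(v+1)/n)$, $v\in\mathbb Z$. Two cells are adjacent if they are consecutive or joined by a chord. Each $G_n$ has the law of $G$.

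Give each edge of $G_n$ conductance $n^\delta$, and let $R^n(x,y)$ be the resistance between the cells of $x$ and $y$. Thus $R^n$ has the law of $n^{-\delta}R_G(\lfloor n\cdot\rfloor,\lfloor n\cdot\rfloor)$.

**Theorem 1.** *For every $\beta>0$ there is a continuous pseudometric $R=R^\omega$ on $\mathbb R$, determined by $\omega$, such that $R^n\to R$ locally uniformly in probability. Moreover:*

1. *For each map $\varphi(x)=ax+b$ with $a>0$, almost surely $R^{\varphi\omega}(\varphi x,\varphi y)=a^\delta R^\omega(x,y)$ for all $x,y$.*
2. *Almost surely, $R(x,y)=0$ exactly when $x=y$ or $\{x,y\}\in\omega$.*
3. *Almost surely, the quotient metric space $(\mathbb X,R)$ has compact closed balls, and $R$ is the resistance metric of a regular, recurrent resistance form.*

In particular, $n^{-\delta}R_G(0,n)$ converges in law, with no slowly varying correction.

Let $\mathfrak m$ be the image on $\mathbb X$ of $\mathbb E[\deg 0]$ times Lebesgue measure. Let $\mathcal X$ be the Hunt process associated with $(\mathbb X,R,\mathfrak m)$, started at $0$. It has a continuous transition density $p_t$ [K2, Theorems 9.4 and 10.4]. So at a fixed time it is almost surely not at a chord, and can be regarded as a real number.

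To compare paths, we embed the spaces in $\mathbb R^{\mathbb Q}$ by
$$\Phi(x)=(R(x,q))_{q\in\mathbb Q},\qquad \Phi_n(v)=(n^{-\delta}R_G(v,\lfloor nq\rfloor))_{q\in\mathbb Q}.$$

**Theorem 2.** *Let $X$ be simple random walk on $G$ started at $0$. The process $\mathcal X$ has continuous paths in $\mathbb X$, and the following convergences hold in distribution.*

1. *The quenched law of $(\Phi_n(X_{\lfloor n^{1+\delta}t\rfloor}))_{t\ge0}$ on Skorokhod space converges to the quenched law of $(\Phi(\mathcal X_t))_{t\geq 0}$.*
2. *For $t_1,\dots,t_k>0$, the quenched law of $(n^{-1}X_{\lfloor n^{1+\delta}t_j\rfloor})_{j\le k}$ on $\mathbb R^k$ converges to that of $(\mathcal X_{t_j})_{j\le k}$.*
3. *If $q_t$ is the transition density, with respect to the degree measure, of the rate-one walk on $G$, then $t^{1/(1+\delta)}q_t(0,0)\to p_1(0,0)$ as $t\to\infty$.*

We treat the self-similar connection probabilities above, as in [DFH1, DFH4]. We do not compute $\delta$.

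### Method

We show that two subsequential limits are comparable, and then that the optimal comparison constants coincide. This scheme is due to Gwynne and Miller [GM]. It was used in [DFH1], and for resistance forms on CLE gaskets by Miller and Yuan [MY]. The use of a variance inequality to show that limits are determined by the environment also comes from the work of Gwynne and Miller.

Our implementation has three ingredients.

- The electric current cannot concentrate on rare local configurations (§3).
- The defect in the comparison of two limits is a nonnegative additive quadratic form. Inserting one chord changes a potential by a multiple of a dipole potential. Together with the Mecke formula, this forces the defect to be a fixed fraction of the energy (§5).
- Transporting the discrete current to the continuum shows that the correct normalisation is a pure power (§6).

**Conventions.** Constants $c,C$ depend only on $\beta$ unless stated otherwise. In $G_n$, a real point stands for its cell, and a real interval for the set of cells meeting it. We write $R^n_I$ for resistance in the induced subgraph $G_n[I]$. An edge or chord *touches* a set if it has an endpoint there. Let $\mathcal G_\varepsilon$ be the σ-field generated by the chords of length at least $\varepsilon$. The algebra $\mathcal A=\bigcup_{\varepsilon>0}\mathcal G_\varepsilon$ generates $\sigma(\omega)$.

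## 2. Preliminaries

### Electrical networks

Consider a finite connected network with energy $\mathcal E(u)=\sum_e c_e(\nabla_eu)^2$ and resistance $R$. Let $\mathcal E_W$ and $\mathcal E_W^+$ be the sums over edges inside $W$ and touching $W$, respectively.

A *charge* is a finitely supported signed measure $\mu$ of total mass zero. Write $\|\mu\|$ for its total variation, and set
$$f_\mu=-\tfrac12\sum_y\mu(y)R(\cdot,y),\qquad R(\mu)=-\tfrac12\sum_{x,y}\mu(x)\mu(y)R(x,y).\tag{1}$$
The function $f=f_\mu$ is the potential of $\mu$, and
$$\mathcal E(f_\mu,u)=\mu(u),\qquad \mathcal E(f_\mu)=R(\mu),\qquad \mathcal E(u)=\sup_\mu\,\big(2\mu(u)-R(\mu)\big).\tag{2}$$

**(N1) Shorting.** Let $f^S$ and $R^S$ denote the potential and resistance after the vertices of $S$ are identified. The function $f-f^S$ is harmonic off $S$, so the maximum principle gives $\operatorname{osc}(f-f^S)=\operatorname{osc}_Sf$. For $\mu=\mathbf 1_x-\mathbf 1_y$, this and reciprocity give
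$$0\le R(x,y)-R^S(x,y)\le \operatorname{osc}_Sf\le\operatorname{diam}_R S.$$
Hence, if two networks coincide after shorting $S$, their resistances differ by at most the larger of the two diameters of $S$.

**(N2) Paths.** The current of $f$ is acyclic. It is therefore the superposition, under a measure $Q$ of mass at most $\|\mu\|$, of paths from positive to negative atoms of $\mu$ along which $f$ decreases. Fix a rule for choosing $Q$, and put
$$J(W)=Q(\text{the path visits }W).$$
Summing potential drops along paths gives $\mathcal E_W(f)\le J(W)\operatorname{osc}_Wf$. If $R_W$ is the resistance in the subgraph induced on $W$, then $(\operatorname{osc}_Wu)^2\le(\max R_W)\,\mathcal E_W(u)$ for every $u$. Thus
$$\mathcal E_W(f)\le(\max R_W)\,J(W)^2.\tag{3}$$

**(N3) Localisation.** For $T\subset U$, let $\operatorname{Cap}^n(T;U)$ be the least energy in $G_n$ of a function equal to $1$ on $T$ and $0$ off $U$. For intervals $T\subset U\subset I$ and $a,b\in T$,
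$$0\le R_U^n(a,b)-R_I^n(a,b)\le R_U^n(a,b)^2\operatorname{Cap}^n(T;U).\tag{4}$$
Indeed, let $\psi$ be the minimiser for the capacity, and let $g$ be the voltage in $G_n[U]$ with $g(a)=1$ and $g(b)=0$. The test function $\min(g,\psi)$, extended by zero, shows that $1/R^n_I(a,b)\le1/R^n_U(a,b)+\operatorname{Cap}^n(T;U)$.

For an interval of vertices $W$, put $\Delta(W)=\max_{x\le y\in W}R_{[x,y]}(x,y)$. This is increasing in $W$ and bounds $\max R_W$. We write $\Delta^n$ for this quantity in $G_n$.

**Lemma 3 (shielding).** *Consider the network induced on a finite interval. Let $\emptyset\neq S\subset B$, where $B$ is a subinterval containing no atom of $\mu$. Suppose $0\le\psi\le1$, $\psi=1$ on $S$, $\psi=0$ off $B$, and $\mathcal E(\psi)\le\kappa$. Then*
$$J(S)^2\le\kappa\,\mathcal E_B^+(f).$$
*Moreover, each of $\mathcal E^+_B(f)$ and $\mathcal E_B^+(f^S)$ is at most $6(1+\kappa\Delta(B))$ times the other.*

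*Proof.* Along a path visiting $S$, the function $\psi$ varies by at least $1$. So $J(S)\le\sum_ec_e|\nabla_ef||\nabla_e\psi|$, and Cauchy–Schwarz gives the first claim.

Fix $o\in S$ and write $u^\flat=\psi\,(u-u(o))$. The product rule gives
$$\mathcal E(u^\flat)\le M\mathcal E_B^+(u),\qquad M=2+2\kappa\Delta(B).$$
The function $h=f-f^S$ is $\mathcal E$-orthogonal to all functions that are constant on $S$. These include $f^S$ and $u-u^\flat$. Also $\mathcal E(f,h^\flat)=\mu(h^\flat)=0$. Therefore
$$\mathcal E(h)=\mathcal E(h,f^\flat),\qquad \mathcal E(h)=\mathcal E(h,h^\flat)=-\mathcal E(f^S,h^\flat).$$
By Cauchy–Schwarz, $\mathcal E(h)\le M\min\{\mathcal E_B^+(f),\mathcal E_B^+(f^S)\}$. The second claim follows because $2+2M\le3M$. ∎

### Consequences of Theorem A

Moment bounds of the following kind appear in [FH]. We include a short proof of the version we need.

**Lemma 4.** *For $1\le q<\infty$ and $1/n\le u\le|I|$,*
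$$\Big\|\max_{W\subset I,\ |W|\le u}\Delta^n(W)\Big\|_q\le C_q\,(u|I|)^{\delta/2}.$$

*Proof.* Work in $G$, and assume $q\ge2/\delta$. Put $a(r)=\max_{j\le r}\|R_{[0,j]}(0,j)\|_q$. Split an interval of length at most $Lr$ into at most $L$ intervals of length at most $r$. Their internal resistances are independent. The triangle inequality, Rosenthal's inequality for nonnegative summands and (A1) give
$$a(Lr)\le C_q\big(Lr^\delta+L^{1/q}a(r)\big).$$
Choose $L$ with $C_qL^{1/q}\le L^\delta/2$. Iterating gives $a(r)\le C_qr^\delta$.

Every subinterval of $[0,2^k]$ is a union of dyadic intervals, at most two of each length. Hence
$$\|\Delta([0,2^k])\|_q\le2\sum_{j\le k}2^{(k-j)/q}a(2^j)\le C_q2^{k\delta}.$$
Finally, each $W$ in the statement lies in one of $O(|I|/u)$ fixed intervals of length $2u$. The norm in question is thus at most $C_q(|I|/u)^{1/q}u^\delta$. ∎

For a lattice ball $S=[x-r,x+r]$ in $G$, let $\widehat S$ be the set of vertices within Euclidean distance $r$ of $S$ or of a neighbour of $S$.

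**Lemma 5.** *The variables $r^\delta\operatorname{Cap}(S;\widehat S)$, $r\ge1$, are tight. Consequently, for each $\eta>0$ there is $K$ such that, for all $x\in\mathbb R$ and $r\ge1/n$,*
$$\mathbb P\big(\operatorname{Cap}^n([x-r,x+r];[x-Kr,x+Kr])>Kr^{-\delta}\big)\le\eta.\tag{5}$$

*Proof.* Let $D$ be the set of edges from $S$ to $[x-2r,x+2r]^c$. Then $\mathbb E|D|\le C$. The graph $G\setminus D$ is independent of $D$ and has the conditional law in (A3).

In $G\setminus D$, let $\chi$ be the minimiser for $\operatorname{Cap}(S;[x-2r,x+2r])$. For each outer endpoint $y$ of an edge of $D$, let $\psi_y$ be the minimiser for $\operatorname{Cap}(\{y\};[y-r,y+r])$. By (A3), (A2) and Rayleigh monotonicity, $r^\delta$ times the sum of all these energies is tight.

The function $\max(\chi,\max_y\psi_y)$ equals $1$ on $S$ and at both ends of each edge of $D$, and it vanishes off $\widehat S$. Its energy in $G$ is at most that sum. This proves tightness.

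For (5), note that an edge joins $S$ to $[x-Lr,x+Lr]^c$ with probability $O(1/L)$. ∎

## 3. The current does not concentrate on rare configurations

For $s>0$, define the *blocks* $I_i=[is,(i+1)s]$ and their enlargements $I_i^+=[(i-1)s,(i+2)s]$. A family $(\xi_i)$ of nonnegative random variables is *local* if each $\xi_i$ is a function of the chords touching $I_i^+$. Set $p=8/\delta$.

**Proposition 6.** *Let $I$ be a compact interval, $\mu$ a charge on $I$, $A\in\mathcal G_\varepsilon$ and $1/n\le s\le1$. Let $J_i=J(I_i^+)$ for the current of $\mu$ in $G_n[I]$. If $(\xi_i)$ is local and $\|\xi_i\|_p\le M$ for all $i$, then*
$$s^\delta\,\mathbb E\Big[\mathbf 1_A\sum_i\xi_iJ_i^2\Big]\le M\Big(C\,\mathbb E[\mathbf 1_AR_I^n(\mu)]+C's^{\delta/2}\Big).$$
*Here $C$ depends only on $\beta$, and $C'$ only on $\beta,I,\mu,\varepsilon$.*

*Proof.* Use lattice units and unit conductances. The current is unchanged, and $\mathcal E(f)=n^\delta R^n_I(\mu)$.

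Fix $i$, and take the cell of $is$ as the origin. Put $r_k=2^k\lceil3ns\rceil$ and $B_k=[-r_k,r_k]$, so that $B_0$ contains the cells of $I_i^+$.

**Step 1: good scales.** The *level* of a vertex is the least $k\ge0$ such that it lies in $B_k$. Let $m$ and $K$ be large constants, chosen below. Call $k$ *covered* if some edge from $B_k$ to $B_k^c$ has endpoints whose levels differ by more than $m$. Write $B_k'=B_{k+m+1}$. For $k\ge m$, let $\Gamma_k$ be the event that, in the graph on all of $\mathbb Z$:

- $k$ is not covered;
- $\operatorname{Cap}(B_k;B_k')\le Kr_k^{-\delta}$;
- both intervals forming $B_k'\setminus B_k$ have $\Delta\le Kr_k^\delta$.

This event depends only on chords that touch $B_k'$ and are not inside $B_k$. Let $\tau$ be the first $k\ge m$ for which $\Gamma_k$ occurs. We claim that $m$ and $K$ can be chosen, depending only on $\beta$, so that
$$\mathbb P(\tau>k)\le C2^{-(1-\delta/4)k}.\tag{6}$$

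Put $\alpha=\delta/12$. For $d\ge2$, let $\chi_{a,d}$ indicate that an edge joins level $a$ to level $a+d$. These indicators are independent, and $\mathbb E\chi_{a,d}\le C2^{-d}$. The number of covered $j\le k$ is at most $\Sigma=\sum_{a\le k}\sum_{d>m}d\chi_{a,d}$. For large $m$,
$$\mathbb E\,2^{(1-\alpha)\Sigma}\le\exp\Big(C(k+1)\sum_{d>m}2^{-\alpha d}\Big)\le2^{\alpha(k+1)}.$$
Hence
$$\mathbb P\big(\Sigma\ge(1-\alpha)k-m\big)\le C2^{-(1-3\alpha)k}.$$

Let $H_j$ be the event that no edge joins $B_{j-m}$ to $B_j^c$. It holds whenever $j$ is not covered. We take $m$ large enough that $\mathbb P(H_j)\ge1/2$.

Let $F_j$ be the event that, after deleting all edges from $B_{j-m}$ to $B_j^c$, the scale $j$ is not covered but $\Gamma_j$ fails. If $j$ is not covered, then $\widehat{B_j}\subset B_j'$. So Lemmas 4 and 5 give
$$\mathbb P(F_j)=\mathbb P(j\text{ not covered},\,\Gamma_j^c\mid H_j)\le b(K),$$
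where $b(K)\to0$ as $K\to\infty$.

The event $F_j$ depends only on edges whose lower level lies in $(j-m,j+m+1]$. These events are thus independent within each residue class modulo $2m+1$. The probability that at least $\alpha k$ of $F_m,\dots,F_k$ occur is at most $2^{k+1}b(K)^{\alpha k/(2m+1)}$, which is at most $2^{1-k}$ for large $K$.

If $\tau>k$, then for every $j\in[m,k]$ either $j$ is covered or $F_j$ occurs. This proves (6).

**Step 2: decoupling at the first good scale.** Let $k_i$ be the first $k\ge m$ such that $B_k'$ contains an atom of $\mu$ or has length at least $\varepsilon$ in the original units. Fix $m\le k<k_i$. Let $\omega^{\rm in}$ consist of the chords inside $B_k$, and set
$$Z=1+r_k^{-\delta}\Delta(B_k),\qquad W=\mathbf 1_A\mathbf 1_{\Gamma_k}\,\mathcal E^+_{B_k'}(f^{B_k}).$$
In energies and in shorting, sets are intersected with $I$. The variable $Z$ is a function of $\omega^{\rm in}$, while $W$ is independent of $\omega^{\rm in}$.

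On $\Gamma_k$ we have $\Delta(B_k')\le Cr_k^\delta Z$. Lemma 3 with $S=B_k$ therefore gives
$$\mathbf 1_A\mathbf 1_{\Gamma_k}J_i^2\le Cr_k^{-\delta}ZW,\qquad W/Z\le C\,\mathbf 1_A\,\mathcal E^+_{B_k'}(f).\tag{7}$$
Since $\mathbb E[1/Z]\ge1/\mathbb EZ\ge c$, the second inequality implies
$$\mathbb EW\le C\,\mathbb E[\mathbf 1_A\mathcal E^+_{B'_k}(f)].$$

The variable $Y=\xi_i\mathbf 1\{\tau>k-2m-1\}$ is a function of the chords touching $B_{k-m}$. On $H_k$ it equals $Y^{\rm in}:=Y(\omega^{\rm in})$. Since $H_k$ is independent of $\omega^{\rm in}$, Hölder's inequality, Lemma 4 and (6) give
$$\mathbb E[Y^{\rm in}Z]\le2\,\mathbb E[YZ]\le CM\,2^{-(1-\delta/4)(1-2/p)k}\le CM\,2^{-(1-\delta/2)k}.$$
By (7) and the inclusion $\Gamma_k\subset H_k$, we have $\mathbf 1_A\xi_iJ_i^2\mathbf 1\{\tau=k\}\le Cr_k^{-\delta}Y^{\rm in}ZW$. Independence now yields
$$\mathbb E[\mathbf 1_A\xi_iJ_i^2;\,\tau=k]\le CM\,2^{-(1-\delta/2)k}\,r_k^{-\delta}\,\mathbb E[\mathbf 1_A\mathcal E^+_{B_k'}(f)].\tag{8}$$

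**Step 3: summation.** As $i$ varies, each edge touches at most $C2^k$ of the sets $B'_k$. The sum of (8) over $i$ and $k<k_i$ is therefore at most
$$CM\sum_k2^{-\delta k/2}(ns)^{-\delta}\,\mathbb E[\mathbf 1_A\mathcal E(f)]\le CMs^{-\delta}\,\mathbb E[\mathbf 1_AR^n_I(\mu)].$$

For the remaining terms, $J_i\le\|\mu\|$ and (6) give
$$\mathbb E[\xi_iJ_i^2;\,\tau\ge k_i]\le C'M2^{-(1-\delta/2)k_i}.$$
Only $C'/s$ indices $i$ contribute. Each has $2^{k_i}\le C'/s$, and at most $C'2^k$ of them have $k_i=k$. These terms thus sum to at most $C'Ms^{-\delta/2}$. ∎

## 4. Subsequential limits

A *rational interval* is a compact interval with distinct rational endpoints.

**Proposition 7.** *Every sequence of integers tending to infinity has a subsequence along which, almost surely, $R_I^n$ converges uniformly to a continuous pseudometric $R_I$ for every rational interval $I$.*

*Proof.* By Lemma 4 and a diagonal argument, it suffices to show that $F_n=R_I^n(x,y)$ is precompact for convergence in probability, for fixed $I,x,y$.

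Let $f$ be the potential of $\mathbf 1_x-\mathbf 1_y$. By (N1), adding a chord $\{a,b\}$ changes $F_n$ by at most $|f(a)-f(b)|$. It changes nothing if $|a-b|\le1/n$, or if one of the two cells misses $I$.

For $u>1/n$, each pair of length in $(u/2,u]$ lies in some $W_j=[ju,(j+2)u]$. The pairs of this length in a given $W_j$ have $\pi$-measure at most $C$. Intersect each $W_j$ with the vertex set of $G_n[I]$. The integral of the squared change over all these pairs is at most
$$C\sum_j\Delta^n(W_j)\,\mathcal E_{W_j}(f)\le CF_n\max_j\Delta^n(W_j).$$
By Lemma 4, this has mean at most $C_Iu^{\delta/2}$.

We now use the Poisson Poincaré inequality [LP, Theorem 18.7],
$$\operatorname{Var}F\le\mathbb E\int\big(F(\omega\cup\{e\})-F(\omega)\big)^2\,\pi(de).$$
Apply it to the chords shorter than $\varepsilon$, and sum over $u=2^{-j}\varepsilon$. For $\varepsilon$ small, this gives
$$\mathbb E\big(F_n-\mathbb E[F_n\mid\mathcal G_\varepsilon]\big)^2\le C_I\,\varepsilon^{\delta/2}\quad\text{for all }n.\tag{9}$$

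Fix $\varepsilon$, and let $e_1,\dots,e_k$ be the chords in $I$ of length at least $\varepsilon$. With probability tending to one, no other chord of that length affects $F_n$. Then $\mathbb E[F_n\mid\mathcal G_\varepsilon]=\phi_{n,k}(e_1,\dots,e_k)$, where the deterministic function $\phi_{n,k}$ on $I^{2k}$ averages over the short chords.

For large $n$, the subgraph on an interval of length at most $\varepsilon/2$ involves only short chords. So $\phi_{n,k}$ is bounded uniformly in $n$. Now move a chord $\{a,b\}$ to $\{a',b\}$, with $|a-a'|\le\varepsilon/2$. By (N1) with $S=\{a,a',b\}$ and Lemma 4, this changes $\phi_{n,k}$ by at most $C(|a-a'|+1/n)^\delta$.

The Arzelà–Ascoli argument shows that $\mathbb E[F_n\mid\mathcal G_\varepsilon]$ is precompact in probability. By (9), so is $F_n$. ∎

We call such a family $R=(R_I)$ a *limit*. By Lemma 4, the convergence also holds in every $L^q$, and limits inherit the moment bounds. By (A2), $R_I(x,y)/|x-y|^\delta$ is bounded below in probability, uniformly in $I$ and $x\ne y$.

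Define $R_I(\mu)$ and $f_\mu$ by (1), and $\mathcal E_I$ by the last formula in (2). Since $R_I(\mu)\ge0$ for all charges, the space $\mathcal F_I=\{u:\mathcal E_I(u)<\infty\}$, taken modulo constants, is a reproducing kernel Hilbert space. All of (2) holds in it, and
$$R_I(x,y)=\sup\{(u(x)-u(y))^2:\ \mathcal E_I(u)\le1\}.$$
The elements of $\mathcal F_I$ are continuous. Hence the potentials of charges with rational atoms and rational masses are dense in it.

**Lemma 8.** *Every limit has the following properties, almost surely, for all rational intervals.*

- **(L1)** *$R_I$ is a function of the chords inside $I$.*
- **(L2)** *For rational $t$, $R^{\omega+t}_{I+t}(x+t,y+t)=R^\omega_I(x,y)$.*
- **(L3)** *Let a rational point $c$ split $I$ into $I'$ and $I''$. Then $u\in\mathcal F_I$ if and only if its restrictions lie in $\mathcal F_{I'}$ and $\mathcal F_{I''}$ and it takes equal values at the two ends of every chord in $I$. In that case $\mathcal E_I(u)=\mathcal E_{I'}(u)+\mathcal E_{I''}(u)$.*
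- **(L4)** *For $\pi$-almost every pair $\{z,a\}\subset I$, adding it to $\omega$ replaces $\mathcal F_I$ by $\{u\in\mathcal F_I:u(z)=u(a)\}$, with the same energy.*

*Proof.* (L1) For each $\eta>0$, $R_I$ is a function of the chords inside the $\eta$-neighbourhood of $I$. Condition on the chords inside $I$ and apply Kolmogorov's zero–one law.

(L2) The discrete identity is exact for $t_n=\lfloor nt\rfloor/n$. The vertex sets of $I+t_n$ and $I+t$ differ by at most one cell at each end. Apply (N1) to the set formed by an end cell and its neighbours. It shows that deleting the end cell changes resistances by at most $n^{-\delta}$ times the lattice length of the longest edge at that cell. This tends to zero in probability.

It remains to note that, for any measurable $F$, the variable $F(\varphi\omega)$ is continuous in probability in the increasing affine map $\varphi$. This is clear when $F$ depends on the numbers of chords in finitely many bounded rectangles away from the diagonal. It follows in general by approximation, because these maps preserve the law of $\omega$.

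(L3) The ends of a chord inside an interval are at discrete resistance at most $n^{-\delta}$. So the constraints from chords inside $I'$ or $I''$ are automatic.

Let $\mathcal H_0$ be the space of functions on $I$ whose restrictions lie in $\mathcal F_{I'}$ and $\mathcal F_{I''}$, with the sum of the two energies. Its resistance $r_0$ is obtained by joining $R_{I'}$ and $R_{I''}$ in series at $c$. The graphs $G_n[I']$ and $G_n[I'']$ share exactly one vertex, so the resistance $r_0^n$ of their union converges uniformly to $r_0$.

Let $\{a_j,b_j\}$, $j\le k$, be the chords in $I$ that cross $c$ and have length at least $\varepsilon$. Let $\mathcal H_\varepsilon\subset\mathcal H_0$ be the subspace on which $u(a_j)=u(b_j)$ for all $j$. By Hilbert space duality, its resistance is
$$r_\varepsilon(x,y)=\inf_{\theta\in\mathbb R^k}r_0\Big(\mathbf 1_x-\mathbf 1_y-\sum_j\theta_j(\mathbf 1_{a_j}-\mathbf 1_{b_j})\Big).$$
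Add the corresponding $k$ edges to the discrete union. By Thomson's principle, its resistance $r^n_\varepsilon$ is given by the same formula, with $r^n_0$ in place of $r_0$ and an extra term $n^{-\delta}|\theta|^2$. The minimiser lies in $[-1,1]^k$, because it consists of values of a unit current. Hence $r^n_\varepsilon\to r_\varepsilon$.

For large $n$, the edges of $G_n[I]$ that are still missing lie inside $[c-\varepsilon,c+\varepsilon]$. By (N1), $|r_\varepsilon-R_I|$ is at most the $r_0$-diameter of this interval, which tends to zero with $\varepsilon$.

Orthogonal projections onto decreasing closed subspaces converge to the projection onto their intersection. So $r_\varepsilon$ also converges to the resistance of $\bigcap_\varepsilon\mathcal H_\varepsilon$. The resistance determines the reproducing kernel, and therefore this intersection is $\mathcal F_I$, with the same energy.

(L4) By the Mecke formula [LP, Theorem 4.1], an almost sure property of $\omega$ also holds almost surely for $\omega\cup\{e\}$, for $\pi$-almost every $e$. Apply (L1) and (L3) with a rational $c$ between $z$ and $a$. ∎

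## 5. Uniqueness up to a constant

**Theorem 9.** *Any two limits $R$ and $\widetilde R$ are deterministic multiples of each other.*

In this section, $n\to\infty$ along the subsequence defining $R$, and $s\to0$ through the values $1/k!$. Fix a rational interval $I$, a charge $\mu$ on $I$ and an event $A\in\mathcal A$. For small $s$, the interval $I$ is a union of blocks, and sums over $i$ run over these blocks. Let $f\in\mathcal F_I$ be the potential of $\mu$ for $R_I$. Put
$$\rho=\mathbb E[\mathbf 1_AR_I(\mu)],\qquad V_i=\operatorname{osc}_{I_i}f,\qquad\Lambda_i=\max R_{I_i},\qquad\widetilde\Lambda_i=\max\widetilde R_{I_i}.$$

**Lemma 10.** *Almost surely, $C^{-1}\mathcal E_I\le\widetilde{\mathcal E}_I\le C\mathcal E_I$. Moreover, there is $c_0=c_0(\beta)>0$ such that, if $\rho>0$, then for all small $s$ and all local $(\xi_i)$,*
$$s^{-\delta}\,\mathbb E\Big[\mathbf 1_A\sum_iV_i^2\Big]\ge c_0\rho,\tag{10}$$
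$$\mathbb E\Big[\mathbf 1_A\sum_i\xi_i\,\mathcal E_{I_i}(f)\Big]\le C\rho\max_i\|\xi_i\|_{2p}.\tag{11}$$

*Proof.* Let $g$ be continuous on $I$, with equal values at the two ends of each chord in $I$. Let $J_i$ be as in Proposition 6.

For fixed $s$ and all large $n$, two adjacent cells of $G_n[I]$ either meet equal or consecutive blocks, or are joined by a chord lying in $I$. So the union of the intervals $g(I_i)$ over the blocks visited by a path is connected. Integrating against $Q$ gives
$$\mu(g)\le\sum_iJ_i\operatorname{osc}_{I_i}g.\tag{12}$$

Take $g\in\widetilde{\mathcal F}_I$. We have $(\operatorname{osc}_{I_i}g)^2\le\widetilde\Lambda_i\widetilde{\mathcal E}_{I_i}(g)$. By (12), Cauchy–Schwarz and (L3),
$$\widetilde R_I(\mu)\le\liminf_n\sum_i\widetilde\Lambda_iJ_i^2.$$
Apply Fatou's lemma and Proposition 6 with $\xi_i=s^{-\delta}\widetilde\Lambda_i$, and let $s\to0$. This gives $\mathbb E[\mathbf 1_A\widetilde R_I(\mu)]\le C\rho$.

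Since $A\in\mathcal A$ is arbitrary, $\widetilde R_I(\mu)\le CR_I(\mu)$ almost surely. By continuity this holds for all $\mu$ at once. Exchanging the two limits proves the first claim.

Taking $g=f$ in (12) gives $R_I(\mu)^2\le\sum_iV_i^2\cdot\liminf_n\sum_iJ_i^2$. By Cauchy–Schwarz and Proposition 6, for small $s$,
$$\rho^2\le\mathbb E\Big[\mathbf 1_A\sum_iV_i^2\Big]\cdot Cs^{-\delta}\rho.$$
This is (10).

The discrete potentials $f^n$ converge uniformly to $f$, by (1). The variational formula in (2) then gives $\mathcal E_{I_i}(f)\le\liminf_n\mathcal E^n_{I_i}(f^n)$. By (3),
$$\sum_i\xi_i\,\mathcal E_{I_i}(f)\le\liminf_n\sum_i\xi_i\Lambda_iJ_i^2.$$
Proposition 6, applied to $s^{-\delta}\xi_i\Lambda_i$, gives (11). ∎

*Proof of Theorem 9.* Let $0<c_*\le C_*<\infty$ be the optimal deterministic constants such that, almost surely, $c_*\mathcal E_W\le\widetilde{\mathcal E}_W\le C_*\mathcal E_W$ for all rational intervals $W$. Suppose that $\lambda=C_*-c_*>0$.

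On $\mathcal F_W=\widetilde{\mathcal F}_W$, define the *defects*
$$\mathcal D_W^+=C_*\mathcal E_W-\widetilde{\mathcal E}_W,\qquad\mathcal D_W^-=\widetilde{\mathcal E}_W-c_*\mathcal E_W.$$
These are nonnegative quadratic forms. They are additive in $W$ by (L3), and their sum is $\lambda\mathcal E_W$.

We will find a sign and a number $\eta>0$, neither depending on $I,\mu,A$, such that the defect $\mathcal D$ with that sign satisfies
$$\mathbb E[\mathbf 1_A\mathcal D_I(f)]\ge\eta\rho.\tag{13}$$
Varying $A$ then gives $\mathcal D_I(f_\mu)\ge\eta\,\mathcal E_I(f_\mu)$ almost surely. By density of potentials, $\mathcal D_I\ge\eta\mathcal E_I$ for all $I$. This contradicts the optimality of $c_*$ or $C_*$.

To prove (13), assume $\rho>0$ and write
$$\langle Y\rangle=\rho^{-1}s^{-\delta}\,\mathbb E\Big[\mathbf 1_A\sum_iY_i\Big].$$
By (10), $\langle V^2\rangle\ge c_0$. Let $x_i$ be the midpoint of $I_i$. For rational $0<t<\sigma<1/4$, set
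$$U_i=[x_i-\sigma s,\,x_i+\sigma s],\qquad T_i=[x_i-ts,\,x_i+ts].$$
We will choose $\sigma$, then $t$, then a constant $K$, all depending only on $\beta$.

Let $g_{ab}$ and $g^i_{ab}$ be the potentials of $\mathbf 1_a-\mathbf 1_b$ for $R_I$ and for $R_{U_i}$, respectively. Write $\operatorname{av}$ for the Lebesgue average over $a,b\in T_i$, and put $\bar R_i=\operatorname{av}R_{U_i}(a,b)$.

**Step 1: choosing the sign.** Let $\Theta_i^\pm$ be the event
$$\operatorname{av}\mathcal D^\pm_{U_i}(g^i_{ab})\ge\lambda\bar R_i/2.$$
At least one of these two events occurs. By (L1) they depend only on the chords inside $U_i$. By (L2) their probabilities do not depend on $i$.

Once $\sigma$ and $t$ are fixed, one of the two signs therefore has $\mathbb P(\Theta_i^\pm)\ge1/2$ for infinitely many $s$. We keep that sign and those values of $s$, and drop the superscript. The choices of $\sigma,t,K$ below do not depend on the sign.

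**Step 2: $\Theta_i$ is nearly independent of $V_i$.** Let $O_i$ be the largest oscillation of $f$ on a subinterval of $I_i$ of length $2\sigma s$. Then
$$O_i^2\le\mathcal E_{I_i}(f)\,\max\{R_{I_i}(y,y'):|y-y'|\le2\sigma s\}.$$
By (11) and Lemma 4, $\langle O^2\rangle\le C\sigma^{\delta/2}$.

Resample the chords inside $U_i$, and denote the resulting variables by $V_i'$ and $O_i'$. For small $s$ this does not affect $A$. The two discrete networks coincide after shorting $U_i$. Applying (N1) and letting $n\to\infty$ gives $|V_i-V_i'|\le O_i+O_i'$.

The resampled configuration is independent of $\Theta_i$. Hence
$$\tfrac12\mathbb E[\mathbf 1_AV_i^2]\le\mathbb E[\mathbf 1_A\mathbf 1_{\Theta_i}V_i'^2]\le2\,\mathbb E[\mathbf 1_A\mathbf 1_{\Theta_i}V_i^2]+8\,\mathbb E[\mathbf 1_AO_i^2].$$
Also $V_i^2\mathbf 1\{O_i>V_i/8\}\le64O_i^2$. For $\sigma$ small enough, it follows that
$$\big\langle V^2\,\mathbf 1_\Theta\mathbf 1\{O\le V/8\}\big\rangle\ge c_0/4-68\langle O^2\rangle\ge c_0/8.\tag{14}$$

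**Step 3: discarding irregular blocks.** Let $\kappa_i=\liminf_n\operatorname{Cap}^n(T_i;U_i)$. Let $\mathcal C_i$ be the set of pairs joining $T_i$ to $I_i\setminus U_i$. Call block $i$ *regular* if
$$\omega\cap\mathcal C_i=\emptyset,\qquad\kappa_i\max_{a,b\in T_i}R_{U_i}(a,b)\le\tfrac18,\qquad\Lambda_i\le Ks^\delta,\qquad\bar R_i\ge s^\delta/K.$$
This is a local event. Its probability can be made close to one, uniformly in $s$ and $i$, as follows.

- The first condition fails with probability $O(t/\sigma)$.
- By (5) and Fatou's lemma, $s^\delta\kappa_i$ is bounded in probability as $t\to0$. The maximum in the second condition has mean at most $C(ts)^\delta$. So the second condition holds with high probability for small $t$.
- For fixed $t$, the last two conditions hold with high probability for large $K$, by Lemma 4 and by (A2) with Fubini's theorem.

Since $V_i^2\le\Lambda_i\mathcal E_{I_i}(f)$, inequality (11) gives
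$$\langle V^2\mathbf 1_{\rm irregular}\rangle\le C\max_i\mathbb P(i\text{ is irregular})^{1/(4p)}.$$
Choose $t$ and $K$ so that this is at most $c_0/16$. Let $\Omega_i$ be the event that $\Theta_i$ occurs, $V_i>0$, $O_i\le V_i/8$, and $i$ is regular. By (14),
$$\langle V^2\mathbf 1_\Omega\rangle\ge c_0/16.\tag{15}$$

**Step 4: dipoles have a large defect.** Work on $\Omega_i$, and write $U=U_i$. For $a,b\in T_i$, we have by (2) and the limit of (4)
$$\begin{aligned}\mathcal E_U(g_{ab}-g_{ab}^i)&=\mathcal E_U(g_{ab})-2R_I(a,b)+R_U(a,b)\\&\le R_U(a,b)-R_I(a,b)\le\tfrac18R_U(a,b).\end{aligned}$$
Since $0\le\mathcal D_U\le\lambda\mathcal E_U$, it follows that
$$\operatorname{av}\mathcal D_U(g_{ab})\ge\tfrac12\operatorname{av}\mathcal D_U(g^i_{ab})-\frac{\lambda\bar R_i}8\ge\frac{\lambda\bar R_i}{8}\ge\frac{\lambda s^\delta}{8K}.\tag{16}$$

**Step 5: inserting a chord.** We still work on $\Omega_i$. Some $z_0\in I_i$ has $|f(z_0)-f(x_i)|\ge V_i/2$. Let $Z\subset I_i$ be an interval of length $2\sigma s$ containing $z_0$. Since $O_i\le V_i/8$,
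$$|f(z)-f(a)|\ge V_i/4\qquad\text{for all }z\in Z,\ a\in U.$$
In particular, $Z$ is disjoint from $U$.

Let $f^e$ be the potential of $\mu$ in the configuration $\omega\cup\{e\}$. By (L4), for almost every $e=\{z,a\}$ with $z\in Z$ and $a\in T_i$, it is an orthogonal projection of $f$. Up to an additive constant,
$$f^e=f-j\,g_{za},\qquad j=\frac{f(z)-f(a)}{R_I(z,a)},\qquad|j|\ge\frac{V_i}{4Ks^\delta}.$$
Therefore
$$\mathcal D_U(g_{za})\le32K^2s^{2\delta}V_i^{-2}\big(\mathcal D_U(f)+\mathcal D_U(f^e)\big).$$

Since $g_{ab}=g_{zb}-g_{za}$, we have $\operatorname{av}\mathcal D_U(g_{ab})\le4\operatorname{av}\mathcal D_U(g_{za})$ for each $z$. Combine these bounds with (16) and average over $z\in Z$. On $Z\times T_i$, the measure $\pi$ is at least $4\beta\sigma t$ times the uniform probability measure. We obtain
$$s^{-\delta}V_i^2\,\mathbf 1_{\Omega_i}\le C_1\Big(\mathcal D_{U_i}(f)+\mathbf 1\{\omega\cap\mathcal C_i=\emptyset\}\int_{\mathcal C_i}\mathcal D_{U_i}(f^e)\,\pi(de)\Big),\tag{17}$$
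where $C_1$ depends only on $\beta$ and $\lambda$.

Adding a chord $e\in\mathcal C_i$ does not change the form $\mathcal D_{U_i}$, by (L1). For small $s$ it does not affect $A$ either. The Mecke formula thus gives
$$\mathbb E\Big[\mathbf 1_A\mathbf 1\{\omega\cap\mathcal C_i=\emptyset\}\int_{\mathcal C_i}\mathcal D_{U_i}(f^e)\,\pi(de)\Big]=\mathbb E\big[\mathbf 1_A\mathbf 1\{|\omega\cap\mathcal C_i|=1\}\,\mathcal D_{U_i}(f)\big].$$

Multiply (17) by $\mathbf 1_A$, take expectations and sum over $i$. Additivity and nonnegativity give $\sum_i\mathcal D_{U_i}(f)\le\mathcal D_I(f)$. By (15),
$$c_0\rho/16\le2C_1\,\mathbb E[\mathbf 1_A\mathcal D_I(f)].$$
This is (13). ∎

## 6. The normalisation is a pure power

Let $\ell(n)=\mathbb ER^n_{[0,1]}(0,1)$. By Theorem A, $c\le\ell(n)\le C$. Proposition 7 and Theorem 9 show that, along the full sequence,
$$R_I^n/\ell(n)\to R_I^*\quad\text{uniformly, in every }L^q.$$
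Here $R^*$ is a constant multiple of a limit, normalised by $\mathbb ER^*_{[0,1]}(0,1)=1$.

For an integer $k\ge1$, the construction of $G_n$ gives
$$R_I^{kn}(x,y)(\omega)=k^{-\delta}R^n_{kI}(kx,ky)(k\omega).$$
Taking expectations shows that $\ell(kn)/\ell(n)$ converges as $n\to\infty$. The limit must be $1$, because $\ell(k^j)$ stays in $[c,C]$ for all $j$. Hence
$$\frac{\ell(kn)}{\ell(n)}\to1,\qquad R^*_I(x,y)(\omega)=k^{-\delta}R^*_{kI}(kx,ky)(k\omega).\tag{18}$$
The second identity extends to all rational $k>0$.

**Proposition 11.** *The sequence $\ell(n)$ converges.*

*Proof.* Fix $0<u<1/2$ and $n\ge2/u$. Let $N=kn$ and $s=1/k$. Consider the unit current from $0$ to $1$ in $G_N[0,1]$, with path measure $Q$ and with $J_i=J(I_i^+)$. Each cell of this graph is contained in exactly one of the blocks $I_0,\dots,I_k$. Define
$$\zeta_i=\sup\big|R^*_{I_i}-R^N_{I_i}/\ell(n)\big|,\qquad w_i=\max\{R^*_{I_i}(y,y'):|y-y'|\le us\}.$$
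Let $d_i$ be the number of chords of length at least $us/2$ that touch $I_i$.

The *window* at $is$ consists of the cells whose left endpoint is within $us$ of $is$. Modify each path as follows: on entering a window, it jumps directly to its last visit to that window. The modified path has at most one jump per window and uses no edge inside a window.

Let $g\in\mathcal F^*_{[0,1+s]}$, and put $a_i=\mathcal E^*_{I_i}(g)^{1/2}$. Evaluate $g$ on a cell at its left endpoint. We split $g(0)-g(1)$ along the modified path into three kinds of increments, and integrate against $Q$.

*Jumps.* Compare both ends of a jump with the centre of its window. Each block is involved in at most four such comparisons. The total contribution is at most $\sum_i4J_i\sqrt{w_i}\,a_i$.

*Edges between different blocks.* Such an edge is not inside a window, so it comes from a chord of length at least $us/2$. The function $g$ agrees at the ends of that chord. Within a cell of $I_i$ we have $R^N_{I_i}=0$, so $g$ varies there by at most $\sqrt{\zeta_i}\,a_i$. The total contribution is at most $\sum_iJ_id_i\sqrt{\zeta_i}\,a_i$.

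*Edges within a block.* In block $i$, these edges form at most $d_i+3$ runs along each path. After integration against $Q$, they form a flow dominated edge by edge by the current. Its divergence $\nu_i$ is a charge with $\|\nu_i\|\le2(d_i+3)J_i$, and its contribution is $\nu_i(g)$.

Let $e_i$ be the energy of the current on the edges within block $i$, so that $\sum_ie_i\le R^N_{[0,1]}(0,1)$. Thomson's principle gives $R^N_{I_i}(\nu_i)\le e_i$. By (1),
$$\nu_i(g)\le\sqrt{R^*_{I_i}(\nu_i)}\;a_i\le\Big(\sqrt{e_i/\ell(n)}+2(d_i+3)\sqrt{\zeta_i}\,J_i\Big)a_i.$$

Now put
$$\xi_i=s^{-\delta}\big(3(d_i+3)\sqrt{\zeta_i}+4\sqrt{w_i}\big)^2.$$
Add the three contributions, apply Cauchy–Schwarz and (L3), and take the supremum over $g$ of unit energy. This gives
$$\sqrt{R^*_{[0,1+s]}(0,1)}\le\sqrt{R^N_{[0,1]}(0,1)/\ell(n)}+\Big(s^\delta\sum_i\xi_iJ_i^2\Big)^{1/2}.\tag{19}$$

The family $(\xi_i)$ is local. By (L2) and (18), the norm $\|\xi_i\|_p=:M(n,u)$ does not depend on $i$ or $k$. The variable $d_i$ is Poisson with mean depending only on $u$ and $\beta$, and $s^{-\delta}\zeta_i\to0$ in every $L^q$ as $n\to\infty$. With Lemma 4, this gives
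$$\limsup_nM(n,u)\le Cu^{\delta/2}.$$

Take $L^2$ norms in (19), apply Proposition 6, and let $k\to\infty$. By (18), $\mathbb ER^*_{[0,1+s]}(0,1)\to1$. Also $\ell(kn)/\ell(k)\to1$, since $n$ is fixed. Therefore
$$1\le\Big(\frac{\liminf_k\ell(k)}{\ell(n)}\Big)^{1/2}+C\,M(n,u)^{1/2}.$$
Let $n\to\infty$ along a sequence attaining $\limsup\ell$, and then let $u\to0$. We get $\liminf\ell\ge\limsup\ell$. ∎

## 7. Proofs of the main theorems

*Proof of Theorem 1.* By §6, $R^n_I$ converges uniformly in probability for every rational interval $I$. By (5), for each compact interval $T$,
$$\operatorname{Cap}^n(T;[-L,L])\to0\quad\text{in probability as }L\to\infty,\text{ uniformly in }n.\tag{20}$$
Let $I$ increase to $\mathbb R$ in (4). This shows that $R^n_{[-L,L]}$ approximates $R^n$ on $T^2$ in probability, uniformly in $n$. Hence $R^n$ converges locally uniformly in probability to a continuous pseudometric $R$.

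Part 1 follows from (L2) and (18) when $a$ and $b$ are rational. The general case follows from the continuity noted in the proof of (L2). For the other two parts, pass to a subsequence along which $R^n\to R$ almost surely.

For part 2, it is clear that $R$ vanishes on chords. Given a rational interval $W$, let $S_n$ be a smallest lattice ball of $G_n$ containing it. By Lemma 5 and Fatou's lemma, almost surely
$$\liminf_n\operatorname{Cap}^n(S_n;\widehat{S_n})<\infty\quad\text{for every such }W.$$
Suppose $x\ne y$ and $\{x,y\}\notin\omega$. Then some neighbourhood of this pair contains no chord. For a sufficiently short $W\ni x$, the cell of $y$ therefore lies outside $\widehat{S_n}$ for all large $n$. Then $R^n(x,y)\ge1/\operatorname{Cap}^n(S_n;\widehat{S_n})$, so $R(x,y)>0$.

For part 3, take finitely many points at positive $R$-distance from each other. The trace of $G_n$ on these points is a network whose conductances are at most $1/R^n(x,y)$. A subsequential limit of these networks has resistance $R$. So $R$ is a resistance metric on $\mathbb X$. By [K1, §2.3] it comes from a resistance form $\mathcal E$, which is given by the variational formula in (2).

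By (20) and Fatou's lemma, almost surely, for every $T$ and $\eta>0$ there is $L$ such that
$$\liminf_n\operatorname{Cap}^n(T;[-L,L])<\eta.$$
The minimisers $\psi_n$ satisfy $|\psi_n(x)-\psi_n(y)|^2\le\mathcal E^n(\psi_n)R^n(x,y)$. So a subsequence converges to a function $\psi$ on $\mathbb X$ with $\psi=1$ on $T$, $\psi=0$ off $[-L,L]$, and $\mathcal E(\psi)\le\eta$.

These cutoffs show that $R(0,y)\to\infty$ as $|y|\to\infty$, so closed balls are compact. They also show that the resistance from $0$ to the complement of a ball diverges with its radius, which is recurrence [Cr, §2.1]. Finally, the bounded functions of finite energy form an algebra that separates points. Multiplying them by the cutoffs and applying the Stone–Weierstrass theorem gives regularity. ∎

For Theorem 2 we use the following result of Croydon [Cr, Theorems 1.2 and 7.1].

> Consider rooted resistance metric spaces $(F_n,R_n,\mathfrak m_n,o_n)$ and $(F,R,\mathfrak m,o)$ with compact closed balls, regular recurrent forms, and locally finite measures of full support. Equip them with continuous maps into a fixed complete separable metric space. Suppose they converge in the spatial Gromov–Hausdorff-vague topology, and that
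> $$\lim_{r\to\infty}\liminf_nR_n(o_n,B_n(o_n,r)^c)=\infty.$$
> Then the images of the associated processes, started at the roots, converge in law on Skorokhod space.

*Proof of Theorem 2.* We may replace $G$ by $G_n$. Let $\mathfrak m_n$ give the cell $v$ mass $\deg(v)/n$. By the ergodic theorem, $\mathfrak m_n$ converges vaguely in probability to $\mathbb E[\deg0]$ times Lebesgue measure.

Given any subsequence, use (5), (20) and the Skorokhod representation theorem to pass to a further subsequence along which, almost surely:

- $R^n\to R$ locally uniformly, and the measures $\mathfrak m_n$ converge vaguely;
- for each integer $L\geq 1$, $\operatorname{Cap}^n(\{0\};[-L,L])$ converges to a limit $\kappa_L$, and $\kappa_L\to0$ as $L\to\infty$.

It suffices to prove almost sure convergence of the quenched laws, and of the rescaled heat kernel, along this subsequence.

The resistance from $0$ to the set of cells outside $[-L,L]$ is $1/\operatorname{Cap}^n(\{0\};[-L,L])$. So an $R^n$-ball of fixed radius stays in a fixed Euclidean interval for large $n$. Since $[-L,L]$ has bounded $R^n$-diameter, Croydon's resistance growth condition also holds.

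On each compact interval, match a point $x$ with its cell. The distortion of this correspondence tends to zero, the measures converge, and $\Phi_n$ converges uniformly to $\Phi$. This gives spatial Gromov–Hausdorff-vague convergence.

The process associated with $(G_n,R^n,\mathfrak m_n)$ is simple random walk jumping at rate $n^{1+\delta}$. Croydon's theorem gives part 1 for this process, and the law of large numbers for its jump times gives the discrete-time statement.

Each jump changes each coordinate of $\Phi_n$ by at most $n^{-\delta}$, so $\Phi(\mathcal X)$ is continuous. The map $\Phi$ is continuous, injective and proper on $\mathbb X$. Hence $\mathcal X$ is continuous.

For part 2, suppose $\Phi_n(v_n)\to\Phi(x)$, where $x$ is not an endpoint of a chord. Then $v_n/n$ is bounded. Any limit point $x'$ satisfies $R(x',q)=R(x,q)$ for all rational $q$. So $R(x,x')=0$, and $x'=x$ by Theorem 1. Chord endpoints form a countable set, and $\mathcal X_t$ has a density. Part 2 thus follows from part 1 by the extended continuous mapping theorem.

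For part 3, let $p^n_t$ be the transition density of the rescaled walk with respect to $\mathfrak m_n$. Then $p_1^n(0,0)$ has the law of $n\,q_{n^{1+\delta}}(0,0)$. The spectral theorem gives $\mathcal E^n(p_1^n(0,\cdot))\le p^n_1(0,0)$, and so
$$|p_1^n(0,x)-p_1^n(0,0)|^2\le R^n(0,x)\,p^n_1(0,0).$$
Average $p^n_1(0,x)$ over $x\in[0,u]$ with respect to $\mathfrak m_n$. By the continuous-time version of part 2, this average converges to the corresponding average of $p_1(0,\cdot)$. The displayed inequality then shows that $p^n_1(0,0)$ is bounded. Letting $u\to0$ shows that $p_1^n(0,0)\to p_1(0,0)$. Since $q_t(0,0)$ is decreasing in $t$, the convergence extends from the times $n^{1+\delta}$ to all $t\to\infty$. ∎
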